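\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,bbm,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Defn}[equation]{Definition}
\newtheorem{Ass}[equation]{Assumption}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\DDD}{\mathcal{D}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\TTT}{\mathcal{T}}
\newcommand{\UUU}{\mathcal{U}}
\newcommand{\Fm}{\mathfrak{m}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\Fq}{\mathfrak{q}}
\newcommand{\Fr}{\mathfrak{r}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\One}{\mathbbm{1}}
\newcommand{\kos}{/\!\!/}
\newcommand{\iHom}{\underline{\operatorname{Hom}}}
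\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Groups with noetherian cohomology]{The Balmer spectrum and stratification for groups with noetherian cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a topological group with finitely many components that acts on a commutative ring $A$, and assume that the classifying space of the identity component has finitely generated cohomology. We show that the Balmer spectrum of the category of equivariant perfect complexes is the homogeneous spectrum of $H^*(BG,A)$, and that in the noetherian case this ring stratifies and costratifies the ind-completion. We also prove stratification for the cochains on every space with noetherian mod $p$ cohomology, which answers a question of Barthel, Castellana, Heard and Valenzuela.
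\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\TTT$ be a rigid tensor triangulated category and $R$ the graded endomorphism ring of its unit. There are two senses in which $R$ may control $\TTT$. The first is that the comparison map of \cite{Bal10},
\[
\rho:\Spc(\TTT)\to\Spec^h(R),
\]
is a homeomorphism, which classifies the thick tensor ideals of $\TTT$. The second, for noetherian $R$, is that the ind-completion of $\TTT$ is stratified by $R$ as in \cite{BIK11b}, so that its localising tensor ideals correspond to the subsets of $\Spec^h(R)$. Costratification \cite{BIK12} is the same statement for Hom-closed colocalising subcategories. Stratification implies the first property when $\TTT$ is End-finite, meaning that $\End^*(M)$ is a noetherian $R$-module for all $M\in\TTT$.

Stratification holds for commutative noetherian rings by Neeman \cite{Ne}, and for representations of a finite group over a field by Benson--Iyengar--Krause \cite{BIK11a}. These two situations are combined when a finite group $G$ acts on a commutative ring $A$. In that case Lau \cite{Lau23} proved that $\rho$ is a homeomorphism for the category of perfect complexes on $[\Spec(A)/G]$. We strengthen the conclusion of his theorem to stratification, and we replace the finiteness of $G$ by a condition on its cohomology.

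\subsection*{The main result}

Let $G$ be a topological group such that $\pi=\pi_0(G)$ is finite, and let $G^\circ$ be the path component of the identity. Let $A$ be a commutative ring with an action of $\pi$, viewed as a local system on $BG$. We put
\[
\TTT_{A,G}=\Perf(A)^{hG},\qquad \DDD_{A,G}=\Ind(\TTT_{A,G}),\qquad R_{A,G}=H^*(BG,A).
\]
Thus $\TTT_{A,G}$ consists of the local systems of perfect complexes of $A$-modules on $BG$. For finite $G$ it is the category studied in \cite{Lau23}. As there, the pair $(\pi,A)$ is called noetherian if $A$ is a finite module over $A^\pi$ and $A^\pi$ is noetherian.

\begin{Thm}
\label{Th:main}
Assume that one of the following conditions holds.
\begin{enumerate}
\item[(a)] The ring $H^*(BG^\circ,\ZZ)$ is finitely generated.
\item[(b)] We have $nA=0$ for some $n\ge1$ such that the ring $H^*(BG^\circ,\FF_p)$ is finitely generated for each prime $p$ dividing $n$.
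\end{enumerate}
Then $\rho:\Spc(\TTT_{A,G})\to\Spec^h(R_{A,G})$ is a homeomorphism. If the pair $(\pi,A)$ is noetherian, then $R_{A,G}$ is noetherian, and it stratifies and costratifies $\DDD_{A,G}$.
\end{Thm}

For finite $G$ condition (a) is empty, and the first assertion is Lau's theorem. More generally, (a) holds for all compact Lie groups by Venkov's theorem. When $A$ has positive characteristic, the hypotheses of the second assertion say precisely that $\TTT_{A,G}$ is End-finite; see Remark \ref{Re:optimal}. The theorem becomes false if one omits the condition on the cohomology or the finiteness of $\pi_0(G)$; see Remark \ref{Re:examples}. We do not know whether finite generation of $H^*(BG^\circ,\QQ)$ alone gives stratification over $\QQ$-algebras.

\subsection*{Cochain algebras}

There is a version of Theorem \ref{Th:main} with no restriction on the fundamental group.

\begin{Thm}
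\label{Th:cochains}
Let $X$ be a connected space and $A$ a commutative noetherian ring such that \textup{(a)} or \textup{(b)} holds with $X$ in place of $BG^\circ$. Then the category of modules over $C^*(X,A)$ is stratified and costratified by $H^*(X,A)$.
\end{Thm}

Barthel--Castellana--Heard--Valenzuela \cite{BCHV22} ask which spaces with noetherian mod $p$ cohomology have a stratified category of $C^*(X,\FF_p)$-modules. By Theorem \ref{Th:cochains} all of them do. In particular these categories satisfy the telescope conjecture, and by \cite[Thm.~C]{BCHV22} the analogue of Chouinard's theorem holds for every $p$-good connected space with noetherian mod $p$ cohomology.

\subsection*{A stable version}

If $G$ is a compact Lie group, the free module $A[G]$ is an object of $\TTT_{A,G}$. Let $\SSS_{A,G}$ be the Verdier quotient by the thick subcategory it generates.

\begin{Cor}
\label{Co:stable}
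For a compact Lie group $G$ and arbitrary $A$, the map $\rho$ restricts to a homeomorphism $\Spc(\SSS_{A,G})\cong\Proj(R_{A,G})$.
\end{Cor}

\subsection*{Recent literature}

Barthel--Benson--Iyengar--Krause--Pevtsova \cite{BBIKP} prove stratification and costratification for finite flat group schemes over a noetherian ring. This includes the second assertion of Theorem \ref{Th:main} for finite groups acting trivially. Lau \cite{Lau26} extends his computation of the Balmer spectrum to finite flat affine groupoids. Group schemes are not treated here.

Stratification of $C^*(X,\FF_p)$ was known for classifying spaces of compact Lie groups \cite{BG}, of $p$-local compact groups \cite{BCHV19} and of Kac--Moody groups \cite{BCHV22}, for noetherian $H$-spaces \cite{BCHV22}, and for certain iterated spherical fibrations \cite{Sh}. Castellana--G\'omez \cite{CG} obtain it, with noetherian coefficients, for discrete groups with a finite model of the classifying space for proper actions. These results rely on geometric information about $X$, which is not available in general.

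\subsection*{Strategy}

Stratification can be checked at one prime of the cohomology ring at a time. As in \cite{Lau23,BBIKP} we pass to the fibers over $\Spec(A^\pi)$, which leads to the cochains on a space $X$ over a field $k$. The method of generic points of \cite{BIKP} allows us to assume that the prime is a rational point $x$.

Suppose that $k$ has characteristic $p$. Then $x$ comes from a point $v\in V\otimes k$, where $V$ is an elementary abelian group which we take as small as possible. A component $Z$ of $\Map(BV,X)$ plays the role of the centraliser of $V$. There are two main steps.

First, we show that $H^*(X)\to H^*(Z)$ is \'etale at the point defined by $v$. Hence $X$ can be replaced by $Z$. The proof applies the algebraic Smith theory of Dwyer--Wilkerson \cite{DW91} to the Tor modules of this homomorphism; for compact Lie groups there is a related localisation theorem of Duflot \cite{Du}.

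Second, the group $BV$ acts on $Z$, and translation by $-v$ moves our point to the origin. There the Koszul objects have finite dimensional cohomology and are built from $k$. Translating back, we find that the Koszul object at $x$ is built from $C^*(BV)$-modules, to which \cite{BIK11a} applies. On the level of cohomology rings, this action was used by Broto--Henn \cite{BH} to estimate the depth.

The number of steps in this construction has a bound which does not depend on $p$. An ultraproduct over all primes then gives the case of characteristic zero.

\subsection*{Structure of the article}

Sections \ref{Se:descent} and \ref{Se:points} contain the formal reductions. Centralisers are studied in section \ref{Se:central}. The field case occupies sections \ref{Se:charp} and \ref{Se:char0}. Section \ref{Se:local} introduces the categories of local systems, and section \ref{Se:change} relates them to their fibers. The two theorems follow in section \ref{Se:main}, and the corollary in section \ref{Se:stable}.

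\subsection*{Notation}

Our triangulated categories come from stable $\infty$-categories, and gradings are cohomological. For an $E_\infty$-ring $C$ we write $\Mod(C)$ for its module category. For a finite sequence $a$ of homogeneous elements, $M\kos a$ is the Koszul object of $M$, and $a^j$ is the sequence of $j$-th powers. The Koszul homology of an ordinary module $N$ is denoted by $H_*(a;N)$. The cohomology of $M\kos a$ is the abutment of a finite spectral sequence which starts with $H_*(a;H^*M)$.

\section{Local cohomology and descent}
\label{Se:descent}

Let $\TTT$ be a small rigid tensor triangulated category such that $R=\End^*(\One)$ is noetherian, and let $\DDD=\Ind(\TTT)$. For $\Fp\in\Spec^h(R)$ we have the idempotent object $\Gamma_\Fp\One$ of \cite{BIK08} and the subcategories
\[
\Gamma_\Fp\DDD=\Gamma_\Fp\One\otimes\DDD,\qquad \Lambda^\Fp\DDD=\iHom(\Gamma_\Fp\One,\DDD).
\]
The first consists of the objects $M$ such that $\Hom^*(P,M)$ is $\Fp$-local and $\Fp$-power torsion for all $P\in\TTT$. As a localising tensor ideal it is generated by $\One_\Fp\kos a$, for any sequence $a$ such that $aR_\Fp$ has radical $\Fp R_\Fp$. It is non-zero by Nakayama's lemma.

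\begin{Defn}
The category $\DDD$ is called minimal at $\Fp$ if every non-zero object of $\Gamma_\Fp\DDD$ generates it as a localising tensor ideal, and every non-zero object of $\Lambda^\Fp\DDD$ generates it as a Hom-closed colocalising subcategory.
\end{Defn}

By \cite[\S7]{BIK11b} and \cite[\S\S8--9]{BIK12}, $\DDD$ is stratified and costratified by $R$ iff it is minimal at every $\Fp$. We recall the consequence for $\TTT$.

\begin{Lemma}
\label{Le:rho}
If $\TTT$ is End-finite and $\DDD$ is stratified by $R$, then $\rho$ is a homeomorphism.
\end{Lemma}

\begin{proof}
Let $M\in\TTT$ and let $a$ generate the annihilator of $\End^*(M)$. Then $M$ and $\One\kos a$ both have support $V(a)$ in the sense of \cite{BIK08}. They generate the same localising tensor ideal, and since they are compact, the same thick tensor ideal. So the support of $M$ in $\Spc(\TTT)$ is $\rho^{-1}(V(a))$. Supports separate points and generate the topology, hence $\rho$ is an embedding. It is surjective by \cite[Thm.~7.3]{Bal10}.
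\end{proof}

\subsection*{Covering primes}

Let $F:\DDD\to\DDD'$ be induced by an exact tensor functor $\TTT\to\TTT'$, where the ring $R'$ of $\TTT'$ is noetherian too. Its right adjoint $U$ preserves coproducts and has a right adjoint $F^!$. By \cite{BDS} we have
\begin{equation}
\label{Eq:projection}
U(Z\otimes FM)\cong UZ\otimes M,\qquad U\iHom(Z,F^!M)\cong\iHom(UZ,M).
\end{equation}

\begin{Defn}
A prime $\Fp'$ of $R'$ covers the prime $\Fp$ of $R$ if $\Gamma_\Fp\One$ lies in the localising subcategory $\Loc(U\Gamma_{\Fp'}\DDD')$.
\end{Defn}

This subcategory is a tensor ideal by \eqref{Eq:projection}, so $\Gamma_\Fp\One$ may be replaced by $\One_\Fp\kos a$. The next lemma is a pointwise form of known descent arguments; compare \cite{BCHS}.

\begin{Lemma}
\label{Le:descent}
If $\Fp'$ covers $\Fp$ and $\DDD'$ is minimal at $\Fp'$, then $\DDD$ is minimal at $\Fp$.
\end{Lemma}

\begin{proof}
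Let $0\ne M\in\Gamma_\Fp\DDD$. Since $\Gamma_\Fp\One\otimes M\ne0$, there is a $Z\in\Gamma_{\Fp'}\DDD'$ with $UZ\otimes M\neq0$, hence $Z\otimes FM\ne0$. By minimality, $\Gamma_{\Fp'}\DDD'\subseteq\Loc(\DDD'\otimes FM)$. Applying $U$ we see that $U\Gamma_{\Fp'}\DDD'$, and with it $\Gamma_\Fp\One$, lies in $\Loc(\DDD\otimes M)$.

Now let $M,N\in\Lambda^\Fp\DDD$ with $M\ne0$. Since $\iHom(\Gamma_\Fp\One,M)\ne0$, there is a $Z\in\Gamma_{\Fp'}\DDD'$ with $\iHom(Z,F^!M)\neq0$. By minimality, $\Lambda^{\Fp'}\DDD'$ lies in the colocalising subcategory generated by $\iHom(\DDD',F^!M)$. This applies to $\iHom(Z',F^!N)$ for each $Z'\in\Gamma_{\Fp'}\DDD'$. As $U$ preserves products, $\iHom(UZ',N)$ lies in the colocalising subcategory generated by $\iHom(\DDD,M)$. Hence so does $\iHom(\Gamma_\Fp\One,N)\cong N$.
\end{proof}

\begin{Lemma}
\label{Le:split}
If $R'$ is finite over $R$ and $\One$ is a retract of $U\One$, then every prime of $R$ is covered by some prime of $R'$.
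\end{Lemma}

\begin{proof}
The object $F\Gamma_\Fp\One$ is the direct sum of the $\Gamma_{\Fp'}\One$ for the finitely many $\Fp'$ over $\Fp$; see \cite[\S7]{BIK12}. So $\Gamma_\Fp\One$ is a retract of $\bigoplus U\Gamma_{\Fp'}\One$. It is a retract of a single summand provided that its endomorphism ring is local.

Let $a$ generate $\Fp$. Then $\End^*(\Gamma_\Fp\One)=\Hom^*(\One,\varprojlim_j\One_\Fp\kos a^j)$. Since $R_\Fp$ is noetherian, the systems $H_i(a^j;R_\Fp)$ are pro-zero for $i>0$. Hence this $R_\Fp$-algebra is the graded $\Fp$-adic completion of $R_\Fp$, and its degree zero part is local.
\end{proof}

\section{Rational points}
\label{Se:points}

Let $C$ be an $E_\infty$-algebra over a field $k_0$ such that $K=H^*(C)$ is a finitely generated connected graded $k_0$-algebra. Put $\delta=1$ in characteristic two and $\delta=2$ otherwise. Let $K^+\subseteq K$ be the sum of the components of degree divisible by $\delta$. For a field extension $k$ of $k_0$ let
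\[
\kappa=k[u^{\pm1}],\qquad |u|=\delta,
\]
viewed as a commutative dg algebra with zero differential. We write $C_\kappa=C\otimes_{k_0}\kappa$ and $K_k=K\otimes_{k_0}k$. By setting $u=1$ we identify graded modules over $H^*(C_\kappa)$ with $\ZZ/\delta$-graded modules over $K_k$. The dimension of such a module means its dimension over $k$ after this identification.

A point is a homomorphism of ungraded $k_0$-algebras $x:K\to k$. It defines a maximal homogeneous ideal $\Fm_x$ of $H^*(C_\kappa)$. If $a=(a_1,\ldots,a_m)$ are homogeneous generators of $K^+$, then $\Fm_x$ is the radical of the ideal generated by
\[
a_x=\bigl(a_i-x(a_i)u^{|a_i|/\delta}\bigr)_{1\le i\le m}.
\]
So $\Gamma_{\Fm_x}\Mod(C_\kappa)$ is generated by $N_x=C_\kappa\kos a_x$. The following is a version of the passage to generic points in \cite{BIKP}.

\begin{Lemma}
\label{Le:generic}
If the kernel of $x$ is a homogeneous prime $\Fp$, then $\Fm_x$ covers $\Fp$ with respect to $\Mod(C)\to\Mod(C_\kappa)$.
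\end{Lemma}

\begin{proof}
Let $P=k_0[t_1,\ldots,t_m]$ with $|t_i|=|a_i|$ and zero differential, and put $W=(C\otimes P)\kos(a_i-t_i)_i$. The sequence $(a_i-t_i)$ is regular on $K\otimes P$ with quotient $K$. Hence $W\cong C$ as a $C$-module, and $f\in P$ acts on it as $f(a)$.

The homomorphism $P\to\kappa$, $t_i\mapsto x(a_i)u^{|a_i|/\delta}$, has as its kernel the inverse image $\Fr$ of $\Fp$. As a $P$-module, $\kappa$ is a non-zero sum of shifts of the graded residue field of $\Fr$. This field is $P_\Fr\kos s$ for a homogeneous regular system of parameters $s$. It follows that the $C$-module $N_x=W\otimes_P\kappa$ is a non-zero sum of shifts of $C_\Fp\kos s(a)$, which generates $\Gamma_\Fp\Mod(C)$.
\end{proof}

\subsection*{Elementary abelian groups}

Let $V$ be an elementary abelian $p$-group of rank $r$ and $S=C^*(BV,\FF_p)$. Let $\xi=(\xi_1,\ldots,\xi_r)$ be the polynomial generators of $H^*(S)$ of degree $\delta$ associated to a basis of the dual of $V$. For a field $k$ of characteristic $p$, the points of $H^*(S)$ are the elements $v\in V\otimes k$, and $\Fm_v$ is the radical of the ideal generated by $\xi_v=(\xi_i-\xi_i(v)u)_i$.

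\begin{Lemma}
\label{Le:elementary}
The category $\Mod(S_\kappa)$ is minimal at $\Fm_v$.
\end{Lemma}

\begin{proof}
For an elementary abelian $p$-group $E$, the category $\Mod(C^*(BE,k))$ is the homotopy category of complexes of injective $kE$-modules. It is minimal at all primes by \cite{BIK11a} and \cite[\S11]{BIK12}.

Let $Y=B\ZZ/2$ if $p=2$ and $Y=BS^1$ otherwise. Then $\Mod(C^*(BV\times Y,k))$ is minimal at all primes. For odd $p$ this follows from Lemmas \ref{Le:descent} and \ref{Le:split}, because $C^*(B\ZZ/p,k)$ is free of rank two over $C^*(BS^1,k)$.

Since $H^*(Y,k)=k[u]$ is a free associative algebra, $S_\kappa$ is equivalent as an associative algebra to $C^*(BV\times Y,k)[u^{-1}]$. This is enough. Indeed, in the module category of an $E_\infty$-ring all localising subcategories are ideals and all colocalising subcategories are Hom-closed, while the subcategories $\Gamma_\Fp$ and $\Lambda^\Fp$ are determined by conditions on cohomology and by orthogonality.
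\end{proof}

\section{Centralisers}
\label{Se:central}

In this section cochains and cohomology have coefficients in $\FF_p$. For an elementary abelian $p$-group $V$ let $H_V=H^*(BV)$. Let $c_V\in H_V$ be the product of all non-zero $\FF_p$-linear combinations of $\xi_1,\ldots,\xi_r$. A connected space is called $p$-finite if its homotopy groups are finite $p$-groups, almost all trivial.

\subsection*{The functor $T$}

Lannes' functor $T_V$ is left adjoint to $H_V\otimes-$ on the category of unstable modules over the Steenrod algebra. It is exact, commutes with colimits and tensor products, and preserves unstable algebras \cite{La}. For an unstable algebra $K$, the degree zero part of $T_VK$ is the ring of continuous $\FF_p$-valued functions on the profinite set of homomorphisms of unstable algebras $\varphi:K\to H_V$. For an unstable $K$-module $M$ we denote the localisation of $T_VM$ at $\varphi$ by $T_V(M;\varphi)$; this is again exact in $M$. We use the following known results.

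\begin{enumerate}
\item[(T1)] If $Y$ is $p$-finite, then $T_VH^*(Y)\cong H^*(\Map(BV,Y))$. In particular the components of $\Map(BV,Y)$, which are $p$-finite, correspond to the homomorphisms $H^*(Y)\to H_V$. See \cite{La,Mo}.
\item[(T2)] If $K$ is noetherian, there are finitely many finite homomorphisms of unstable algebras $K\to H_{V_i}$ whose kernels have nilpotent intersection. See \cite{Re,BZ,HLS}.
\item[(T3)] If $K$ is noetherian, then so is $T_V(K;\varphi)$. See \cite{DW91,He}.
\item[(T4)] If $K$ is connected and noetherian and $\varphi$ factors over the augmentation, the natural map $K\to T_V(K;\varphi)$ is bijective. See \cite[\S3]{DW90}.
\item[(T5)] If $M$ is an unstable $H_V$-module which is finitely generated over $H_V$, the natural map $M\to T_V(M;\id)$ is bijective after inverting $c_V$. See \cite{DW91,LZ}.
\end{enumerate}

\subsection*{The centraliser of a point}

Let $X$ be a connected space such that $K=H^*(X)$ is noetherian, and let $C=C^*(X)$. We fix an algebraically closed field $k$ of characteristic $p$ and a point $x:K\to k$. By (T2) and lying over we can write
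\[
x=v\circ\varphi
\]
where $\varphi:K\to H_V$ is finite and $v\in V\otimes k$. After shrinking $V$ we may assume that $v$ lies in no hyperplane defined over $\FF_p$, which means that
\begin{equation}
\label{Eq:euler}
c_V(v)\ne0.
\end{equation}

There is a tower of $p$-finite spaces $X\to\ldots\to X_2\to X_1$ with $C\cong\varinjlim C^*(X_n)$. To construct it, start with a product of Eilenberg--Mac Lane spaces given by generators of $K$. Then pass repeatedly to a component of the homotopy fiber of a class that vanishes on $X$. Only countably many classes occur, so all of them can be treated in one sequence.

Let $Z_n$ be the component of $\Map(BV,X_n)$ determined by $\varphi$, and put
\[
C'=\varinjlim C^*(Z_n),\qquad K'=H^*(C').
\]
Then $K'=T_V(K;\varphi)$ by (T1), and this is a connected noetherian algebra by (T3). We view $BV$ as a topological abelian group. It acts on the tower $(Z_n)$ by translation of the argument. Since the $Z_n$ are connected, we can choose a point $z_0$ of their homotopy limit. Evaluation at $0$, the action, and $z_0$ give maps of $E_\infty$-algebras
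\[
\iota:C\to C',\qquad \mu:C'\to C'\otimes S,\qquad\varepsilon:C'\to\FF_p,
\]
where $S=C^*(BV)$. Let $\psi=(\varepsilon\otimes1)\mu:C'\to S$. We use the same letters for the maps in cohomology; there we have $\psi\iota=\varphi$. Thus $y=v\circ\psi$ is a point of $K'$ above $x$. An index $y$ will denote localisation at this point.

\begin{Lemma}
\label{Le:central}
The homomorphism $T_V(K;\varphi)\to T_V(K';\psi)$ induced by $\iota$ is bijective.
\end{Lemma}

This is well known; we include the short argument.

\begin{proof}
By (T1) the map is induced by restriction to $BV\times\{0\}$ on the component of $(b,b')\mapsto z_0(b+b')$ in $\Map(BV\times BV,X_n)$. The automorphism $(b,b')\mapsto(b+b',b')$ fixes $BV\times\{0\}$, so we may use the component of $(b,b')\mapsto z_0(b)$ instead. Then the restriction map is evaluation at $0$ on the component of the constant maps in $\Map(BV,Z_n)$. Now apply (T4) to $K'$.
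\end{proof}

\begin{Prop}
\label{Pr:etale}
Let $k$ be a $K_k$-module via $x$. Then $\Tor_i^{K_k}(K'_{k,y},k)$ is zero for $i>0$, and it is equal to $k$ for $i=0$.
\end{Prop}

\begin{proof}
Let $B=K'\otimes H_V$ and let $\chi=(\psi,\id):B\to H_V$. The bar complex
\[
Q_j=K'\otimes K^{\otimes j}\otimes H_V
\]
is a complex of unstable $B$-modules with an augmentation $Q\to H_V$ given by $\chi$. Its homology modules $\Tor_i^K(K',H_V)$ are finite over $B$, because $K$ and $K'$ are noetherian and $\varphi$ is finite.

Since $T_V$ commutes with tensor products, the complex $T_V(Q;\chi)$ computes
\[
\Tor^{T_VK}_*\bigl(T_V(K';\psi),T_V(H_V;\id)\bigr).
\]
By Lemma \ref{Le:central} the first argument is the localisation $T_V(K;\varphi)$ of $T_VK$, and the second argument is a module over this localisation. So the result is $T_V(H_V;\id)$ in degree zero. As $\chi$ is surjective, we have $T_V(N;\chi)=T_V(N;\id)$ for every unstable $H_V$-module $N$. Hence $T_V(-;\chi)$ turns $Q\to H_V$ into a quasi-isomorphism.

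Let $M$ be a homology module of the cone of $Q\to H_V$. It is a finite unstable $B$-module with $T_V(M;\chi)=0$. Its quotient $\bar M=M\otimes_BH_V$ is finite over $H_V$ and satisfies $T_V(\bar M;\id)=0$. By (T5) a power of $c_V$ annihilates $\bar M$. By \eqref{Eq:euler} and Nakayama's lemma, the localisation of $M\otimes k$ at the point $v\circ\chi=(y,v)$ is zero.

Thus $Q\otimes k\to H_V\otimes k$ is a quasi-isomorphism after localisation at $(y,v)$. Both sides are then bounded above complexes of flat modules over $H_V\otimes k$, and base change along $v:H_V\otimes k\to k$ gives the assertion.
\end{proof}

\begin{Cor}
\label{Co:etale}
The natural maps
\[
N_x\to C'_{\kappa,y}\kos a_x\qquad\text{and}\qquad H_*(a_x;K_k)\to H_*(a_x;K'_{k,y})
\]
are isomorphisms.
\end{Cor}

\begin{proof}
Let $M$ be a $K_k$-module of finite length supported at $x$. By Proposition \ref{Pr:etale} and induction on the length, $M\to K'_{k,y}\otimes^L_{K_k}M$ is a quasi-isomorphism. This applies to $H^*(N_x)$ and to $H_*(a_x;K_k)$, so the assertions follow from the K\"unneth spectral sequence.
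\end{proof}

\section{The field case: positive characteristic}
\label{Se:charp}

We keep the notation of section \ref{Se:central}.

\begin{Lemma}
\label{Le:finite}
A $C'$-module whose cohomology has finite dimension $h$ admits a filtration with $h$ quotients, each of which is a shift of the module $\FF_p$ defined by $\varepsilon$.
\end{Lemma}

\begin{proof}
We pass to strictly unital minimal $A_\infty$-models of the algebra and the module. The operation with $j$ inputs from the algebra has degree $1-j$. If these inputs have positive degree, it therefore raises the degree in the module by at least one. Since $K'$ is connected, any homogeneous flag which refines the filtration by degree consists of submodules, and a one-dimensional module is unique up to shift.
\end{proof}

\begin{Prop}
\label{Pr:building}
Let $m$ be the length of the sequence $a$ and let $\ell\ge\dim H_*(a_x;K_k)$. There is an integer $n$, depending only on $m$ and $\ell$, with the following property. The $C_\kappa$-module $N_x$ is a retract of a module which has a filtration with at most $n$ quotients, each of which is the restriction along $\psi\iota$ of an $S_\kappa$-module whose cohomology is annihilated by $\xi_v^n$.
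\end{Prop}

The uniformity of $n$ is needed only in section \ref{Se:char0}.

\begin{proof}
A number is called bounded if it has a bound in terms of $m$ and $\ell$. The rank $r$ of $V$ is at most $m$ since $\varphi$ is finite. We will use two elementary estimates for Koszul homology: adding an element to a sequence multiplies the dimension at most by $2$, and replacing one element by its $j$-th power multiplies it at most by $j$.

\smallskip
(1) \emph{Parameters at the origin.}
The endomorphism $\tau=(1\otimes v)\mu$ of $K'_k$ is invertible, with inverse defined by $-v$. It preserves the $\ZZ/\delta$-grading, and $\varepsilon\tau=y$. So it identifies $K'_{k,y}$ with the localisation $\OOO$ of $K'_k$ at $\varepsilon$. Let $b=\tau(a_x)$. By Corollary \ref{Co:etale} we have $\dim H_*(b;\OOO)\le\ell$, in particular $\dim\OOO/b\OOO\le\ell$. Hence the maximal ideal of $\OOO$ has at most $m+\ell$ generators, and $K'$ is generated by at most $m+\ell$ homogeneous elements of positive degree.

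Let $c$ be the sequence of those generators which lie in $K'^+$. The others have square zero, so $b^j\subseteq c\OOO$ for $j=m+\ell+1$. The Koszul homology of $c$ is supported at $\varepsilon$, and we obtain
\[
\dim H_*(c;K')=\dim H_*(c;\OOO)\le\dim H_*(c,b^j;\OOO)\le2^{m+\ell}j^m\ell.
\]
Consequently, if $d$ is bounded, then $H^*(C'\kos c^d)$ has bounded dimension.

\smallskip
(2) \emph{A Koszul object on the product.}
By Corollary \ref{Co:etale} we may regard $N_x$ as the $C'_\kappa$-module $C'_{\kappa,y}\kos a_x$. Consider the $(C'\otimes S)_\kappa$-module
\[
L=N_x\otimes_\kappa(S_\kappa\kos\xi_{-v}).
\]
The second factor is a non-zero free $\kappa$-module of dimension at most $2^r$. So $N_x$ is a retract of $L$ over $C'_\kappa$, and $\dim H^*(L)\le2^r\ell$.

The module $L$ is the localisation at $(y,-v)$ of a Koszul object on $m+r$ elements. Hence $\End^*(L)$ is supported at $(y,-v)$ and has dimension at most $2^{m+2r}\ell\le d$, where $d=8^m\ell$. It follows that the $d$-th power of any homogeneous element which vanishes at $(y,-v)$ acts as zero on $L$.

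This applies to the elements $1\otimes\xi_{-v}$. It also applies to $\mu(c)$, because by associativity of the action the point $(y,-v)\circ\mu$ is $(v-v)\circ\psi=\varepsilon$. Therefore $L$ is a retract of
\[
L\kos\mu(c)^d=L\otimes_{\mu,C'}(C'\kos c^d).
\]
By (1) and Lemma \ref{Le:finite}, this module has a filtration of bounded length whose quotients are shifts of $\bar L=L\otimes_{\mu,C'}\FF_p$.

\smallskip
(3) \emph{Translation.}
The action map $Z_n\times BV\to Z_n$ is the composite of the involution $(z,w)\mapsto(w\cdot z,-w)$ with the first projection. This identifies $(C'\otimes S)\otimes_{\mu,C'}\FF_p$ with $S$. The resulting map $C'\otimes S\to S$ is induced by $w\mapsto(w\cdot z_0,-w)$, so it is $\psi$ on $C'$ and inversion on $S$. Hence $\bar L$ is an $S_\kappa$-module, and its $C_\kappa$-module structure is the restriction along $\psi\iota$. Since $1\otimes\xi_{-v}$ maps to $-\xi_v$, its cohomology is annihilated by $\xi_v^d$.
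\end{proof}

\begin{Thm}
\label{Th:charp}
Let $X$ be a connected space such that $H^*(X,\FF_p)$ is noetherian, and let $k_0$ be a field of characteristic $p$. Then $\Mod(C^*(X,k_0))$ is minimal at every prime.
\end{Thm}

\begin{proof}
We have $C^*(X,k_0)=C\otimes k_0$ since the cohomology has finite type. A given homogeneous prime $\Fp$ is the kernel of a point $x$ with values in an algebraically closed extension $k$ of $k_0$. By Lemma \ref{Le:generic} it is covered by $\Fm_x$. By Proposition \ref{Pr:building}, $\Fm_x$ is covered by $\Fm_v$. We conclude by Lemmas \ref{Le:elementary} and \ref{Le:descent}.
\end{proof}

\section{The field case: characteristic zero}
\label{Se:char0}

Fix a non-principal ultrafilter $\UUU$ on the set of odd primes. The ultraproduct $\prod_\UUU=\varinjlim_{I\in\UUU}\prod_{p\in I}$ of complexes is exact and lax symmetric monoidal, and it commutes with cohomology in each degree. The words `almost all' refer to $\UUU$.

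\begin{Thm}
\label{Th:char0}
Let $X$ be a connected space such that the ring $K=H^*(X,\ZZ)$ is finitely generated, and let $k_0$ be a field of characteristic zero. Then $\Mod(C^*(X,k_0))$ is minimal at every prime $\Fp$.
\end{Thm}

\begin{proof}
The groups $H_i(X,\ZZ)$ are finitely generated by \cite[Prop.~3F.12]{Ha}, so the formation of $C=C^*(X,\ZZ)$ commutes with extension of coefficients. Since $K$ is noetherian, its torsion has finite exponent. For almost all $p$ it has no $p$-torsion, and then $H^*(X,\FF_p)=K/p$. Let $a=(a_1,\ldots,a_m)$ be homogeneous generators of the even part of $K$.

Choose algebraically closed fields $k_p$ of characteristic $p$ and of cardinality greater than that of $k_0$. Their ultraproduct $k$ is algebraically closed of characteristic zero, and the fraction field of $(K\otimes k_0)/\Fp$ embeds into it. This makes $k$ an extension of $k_0$ and gives a point $x$ with kernel $\Fp$. By Lemmas \ref{Le:generic} and \ref{Le:descent} it suffices to show that $\Mod(C\otimes\kappa)$ is minimal at $\Fm_x$.

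The restriction of $x$ to $K$ factors over a finitely presented commutative ring. So it is the ultraproduct of points $x_p:K/p\to k_p$, defined for almost all $p$. We have $\kappa=\prod_\UUU\kappa_p$ with $\kappa_p=k_p[u^{\pm1}]$, and there is a natural map of $C\otimes\kappa$-modules
\begin{equation}
\label{Eq:ultra}
N_x\to\textstyle\prod_\UUU N_{x_p}.
\end{equation}
We claim that it is an isomorphism. Let $P$ be a finite graded free resolution of $K$ over $\ZZ[t_1,\ldots,t_m]$, where $t_i$ acts as $a_i$. For almost all $p$, the Koszul homology $H_*(a_{x_p};K\otimes k_p)$ is the homology of the base change of $P$ along $t_i\mapsto x_p(a_i)\in k_p$. The same holds for $x$ and $k$. Since $P$ has finite rank, the complex for $x$ is the ultraproduct of the complexes for $x_p$. So $C\otimes\kappa\to\prod_\UUU(C\otimes\kappa_p)$ induces an isomorphism on the Koszul homology of $a_x$, and the claim follows. We also see that $\dim H_*(a_{x_p};K\otimes k_p)$ is at most the rank $\ell$ of $P$.

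We apply Proposition \ref{Pr:building} to the points $x_p$. This gives maps $C\to C^*(BV_p,k_p)$, points $v_p$, and one integer $n$ for almost all $p$. The rank of $V_p$ is at most $m$, so it has the same value $r$ for almost all $p$. Put
\[
S=\bigl(\textstyle\prod_\UUU C^*(BV_p,k_p)\bigr)\otimes_k\kappa.
\]
This is an algebra over $C\otimes\kappa$ which maps to $\prod_\UUU(C^*(BV_p,\FF_p)\otimes\kappa_p)$. Its cohomology is the tensor product of $\kappa[\xi_1,\ldots,\xi_r]$ with an exterior algebra on $r$ classes of degree one, and the $v_p$ define a point $v\in k^r$.

Take the ultraproduct of the filtrations and retractions of Proposition \ref{Pr:building}. By \eqref{Eq:ultra}, $N_x$ lies in the thick subcategory generated by restrictions of $S$-modules whose cohomology is annihilated by $\xi_v^n$. Hence $\Fm_v$ covers $\Fm_x$.

Finally, $H^*(S)$ is a free graded-commutative $\kappa$-algebra. In characteristic zero this implies that $S$ is equivalent to $H^*(S)$ with zero differential. So $v$ defines a map $S\to\kappa$, and $S\kos\xi_v$ is a finite extension of shifts of $\kappa$. Thus $\Fm_v$ is covered by the zero ideal of the graded field $\kappa$. Since $\Mod(\kappa)$ is minimal, two applications of Lemma \ref{Le:descent} finish the proof.
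\end{proof}

\section{Local systems of perfect complexes}
\label{Se:local}

We treat Theorems \ref{Th:main} and \ref{Th:cochains} together. Let $\tilde X\to X$ be a Galois covering of connected spaces with finite group $\pi$. For a subgroup $I\subseteq\pi$ let $X_I=\tilde X/I$. Let $A$ be a commutative ring with an action of $\pi$, and let $A\pi$ be the skew group ring.

\begin{Ass}
\label{As}
Either $\Lambda=\Lambda_0=\ZZ$, or $\Lambda=\ZZ/p^e$ and $\Lambda_0=\FF_p$. The ring $H^*(\tilde X,\Lambda_0)$ is finitely generated, and $A$ is a $\Lambda$-algebra.
\end{Ass}

This is assumed in sections \ref{Se:local} and \ref{Se:change}. It implies that the $\Lambda$-modules $H_i(\tilde X,\Lambda)$ are finitely generated. So the chain complex of $\tilde X$ is homotopy equivalent to a complex of finite projective $\Lambda\pi$-modules, and $H^*(X,-)$ commutes with filtered colimits of $\Lambda\pi$-modules.

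Let $D(X,A)=\varprojlim_XD(A)$ be the category of local systems of complexes of $A$-modules, twisted by the action on $A$. Let $\TTT(X,A)$ be the full subcategory of all $M$ such that the underlying complex is perfect and $H^*(M)$ is annihilated by a power of the augmentation ideal of $\ZZ[\pi_1(\tilde X)]$. The second condition says that $M$ is a finite extension in $D(X,A)$ of shifts of $A\pi$-modules. Since Tor and Ext of $A\pi$-modules over $A$ are again $A\pi$-modules, $\TTT(X,A)$ is stable under tensor products and duals. Similarly it is functorial in $A$. We put
\[
\DDD(X,A)=\Ind\TTT(X,A),\qquad R_A=\End^*(\One)=H^*(X,A).
\]
For $X=BG$ and $\tilde X=BG^\circ$ the second condition is empty, and $\TTT(X,A)=\TTT_{A,G}$.

\subsection*{Finiteness}

The next two results follow by standard arguments.

\begin{Lemma}
\label{Le:lift}
Let $Y$ be a space and $w\in H^*(Y,\FF_p)$ a class of even degree. Then $w^{p^j}$ lifts to $H^*(Y,\ZZ/p^{j+1})$. If $H^*(Y,\ZZ)$ is noetherian, then $w^{p^j}$ lifts to $H^*(Y,\ZZ)$ for large $j$.
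\end{Lemma}

\begin{proof}
The obstruction to lifting from $\ZZ/p^j$ to $\ZZ/p^{j+1}$ is a derivation with values in $H^*(Y,\FF_p)$, so it vanishes on $p$-th powers of even classes. If a class comes from $\ZZ/p^{j+1}$, its integral Bockstein is $p^j$ times a $p$-power torsion class. In the noetherian case this is zero for large $j$.
\end{proof}

\begin{Prop}
\label{Pr:finite}
If $(\pi,A)$ is noetherian, then $R_A$ is noetherian, and $H^*(X,N)$ is finite over $R_A$ for each finite $A\pi$-module $N$. In particular $\TTT(X,A)$ is End-finite, and the rings $H^*(X_I,A)$ are finite over $R_A$.
\end{Prop}

\begin{proof}
For an even class $w\in H^*(\tilde X,\Lambda_0)$, the Evens norm of $1+w$ restricts to $\prod_{g\in\pi}(1+gw)$; see \cite{FM}. So $w$ is integral over the even part of $H^*(X,\Lambda_0)$. Using Lemma \ref{Le:lift} we find a polynomial ring $B$ over $\ZZ$ in finitely many even variables and a homomorphism $B\to H^*(X,\Lambda)$ such that $H^*(\tilde X,\Lambda_0)$ is finite over $B$.

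Then $W=H^*(\tilde X,N)$ is finite over the noetherian ring $A^\pi\otimes B$. For $\Lambda=\ZZ$ this follows from the universal coefficient sequence. Otherwise we filter $N$ so that $pN=0$, in which case $W=H^*(\tilde X,\FF_p)\otimes N$. By Evens' theorem \cite[Thm.~6.1, Cor.~6.2]{Ev}, the ring $H^*(\pi,A^\pi)\otimes B$ is noetherian and $H^*(\pi,W)$ is finite over it. This ring maps to $R_A$, so it acts on the spectral sequence $H^*(\pi,W)\Rightarrow H^*(X,N)$. Hence $H^*(X,N)$ is finite over it too. The last assertions follow by d\'evissage and by Shapiro's lemma.
\end{proof}

\begin{Lemma}
\label{Le:colim}
Assume that $\tilde X$ is simply connected. If $A=\varinjlim A_i$ is a filtered colimit of $\Lambda$-algebras with an action of $\pi$, then $\TTT(X,A)\cong\varinjlim\TTT(X,A_i)$.
\end{Lemma}

\begin{proof}
The functor is fully faithful because $H^*(X,-)$ commutes with filtered colimits of uniformly bounded complexes. Let $E$ be the space of perfect complexes over $A$ with Tor-amplitude in a given interval. It is truncated, and it is the colimit of the corresponding spaces $E_i$. An object of $\TTT(X,A)$ with this amplitude is a section of a fibration over $X$ with fiber $E$, pulled back from $B\pi$.

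We descend the section along the Postnikov tower of $E$. On the $1$-truncation it comes from $B\pi$ and is given by finitely many data and relations, so it descends to some $E_i$. At each of the finitely many further stages, the obstruction to lifting and the difference of two liftings lie in the cohomology of $X$ with coefficients in the $\Lambda\pi$-module $\pi_j(E_i,M)=\Ext^{1-j}(M,M)$, where $j\ge2$. These groups commute with the colimit.
\end{proof}

\section{Change of coefficients}
\label{Se:change}

Assume that $(\pi,A)$ is noetherian, and let $\Fq\in\Spec(A^\pi)$. Following \cite{Lau23} we consider the reduced fiber $A(\Fq)$ of $A$ over $\Fq$. It is the quotient of $A_\Fq$ by its Jacobson radical, and it is a finite product of fields which are permuted transitively by $\pi$. Let $k$ be one of the factors, $D\subseteq\pi$ its stabiliser, and $I\subseteq D$ the kernel of the action on $k$. The pair $(\pi,A(\Fq))$ is noetherian.

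For finite groups the following lemma is part of the base change theorem of \cite{Lau23}.

\begin{Lemma}
\label{Le:injective}
The map $\Spec^h(R_{A(\Fq)})\to\Spec^h(R_A)$ is injective.
\end{Lemma}

\begin{proof}
Since $R_{A_\Fq}$ is a localisation of $R_A$, we can assume that $A=A_\Fq$. We show that each even class $z\in R_{A(\Fq)}$ has a power in the image of $R_A$.

Shapiro's lemma and Galois descent give $R_{A(\Fq)}=H^*(X_I,k)^{D/I}$. Under this identification, the transfer $\tr$ from $X_I$ to $X$ acts on the summand $H^*(X_I,k)$ of $H^*(X_I,A(\Fq))$ as $\sum_{g\in D/I}g$. It is surjective because the trace of $k/k^D$ is. So
\[
z=\tr\Bigl(\sum c_iw_i\Bigr)
\]
with $c_i\in k\subseteq A(\Fq)$ and with even classes $w_i$ on $X_I$ defined over the prime field of $k$. The transfer is natural in the coefficients.

If $k$ has characteristic zero, then $A$ is a $\QQ$-algebra. The $c_i$ lift to $A^I$ by averaging, so $z$ lifts.

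If $k$ has characteristic $p$, then $z^q=\tr(\sum c_i^qw_i^q)$ for each power $q$ of $p$. For large $q$, the class $w_i^q$ lifts to $H^*(X_I,\Lambda)$ by Lemma \ref{Le:lift} and Proposition \ref{Pr:finite}. Let $\tilde c_i\in A$ be a lift of $c_i$ and let $q_0$ be the $p$-part of $|I|$. The coefficient of $t^{q_0}$ in $\prod_{g\in I}(1+g(\tilde c_i)t)$ lies in $A^I$. It reduces to $\binom{|I|}{q_0}c_i^{q_0}$, and this binomial coefficient is prime to $p$. So $c_i^q$ lifts to $A^I$ for $q\ge q_0$.
\end{proof}

\begin{Prop}
\label{Pr:fiber}
Every homogeneous prime $\Fp$ of $R_A$ with degree zero part $\Fq$ is covered by a prime of $R_{A(\Fq)}$ with respect to $F:\DDD(X,A)\to\DDD'=\DDD(X,A(\Fq))$.
\end{Prop}

\begin{proof}
Let $h:D(X,A)\to\DDD(X,A)$ be the restricted Yoneda functor. It is exact, and by adjunction we have $UZ=h(Z)$ for $Z\in\TTT(X,A(\Fq))$.

Let $t$ generate $\Fq$. Since cohomology commutes with localisation, the object $\One_\Fq\kos t$ of $\DDD(X,A)$ is the image under $h$ of the Koszul complex of $t$ over $A_\Fq$. The cohomology of this complex has finite length over $A_\Fq$. We filter it by the powers of the radical and see that the complex is a finite extension of shifts of finite $A(\Fq)\pi$-modules. These are objects of $\TTT(X,A(\Fq))$. Hence $\One_\Fq\kos t$ lies in the tensor ideal $\Loc(U\DDD')$, and so does $\Gamma_\Fp\One$. Tensoring with $\Gamma_\Fp\One$ gives
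\[
\Gamma_\Fp\One\in\Loc\bigl(U(\DDD'\otimes F\Gamma_\Fp\One)\bigr).
\]
In particular $F\Gamma_\Fp\One$ is non-zero. Its support lies over $\Fp$, so it consists of a single prime $\Fp'$ by Lemma \ref{Le:injective}. Thus $F\Gamma_\Fp\One\in\Gamma_{\Fp'}\DDD'$, and $\Fp'$ covers $\Fp$.
\end{proof}

\begin{Prop}
\label{Pr:fields}
The category $\DDD(X,A(\Fq))$ is minimal at every prime.
\end{Prop}

\begin{proof}
Let $J$ be a Sylow $p$-subgroup of $I$ if $k$ has characteristic $p$, and $J=1$ in characteristic zero. We form $\TTT(X_J,k)$ with respect to the covering $\tilde X\to X_J$. The only simple $kJ$-module is $k$, so this category is generated by its unit, and
\[
\DDD(X_J,k)=\Mod(C^*(X_J,k)).
\]
It is minimal at every prime. In characteristic $p$ this is Theorem \ref{Th:charp}, as $H^*(X_J,\FF_p)$ is noetherian by Proposition \ref{Pr:finite}. In characteristic zero we have $\Lambda=\ZZ$, and Theorem \ref{Th:char0} applies.

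Consider the functor $\DDD(X,A(\Fq))\to\DDD(X_J,k)$. The object $U\One$ is the $A(\Fq)\pi$-module coinduced from the $J$-module $k$, so $H^*(X_J,k)$ is finite over $R_{A(\Fq)}$. For $c\in k$, multiplication by $c$ followed by the transfer is a map $U\One\to\One$. Its composite with the unit is an element of the field $A(\Fq)^\pi\cong k^D$, namely $[I:J]\tr_{k/k^D}(c)$. This is non-zero for suitable $c$, so $\One$ is a retract of $U\One$. Now apply Lemmas \ref{Le:split} and \ref{Le:descent}.
\end{proof}

\section{Stratification: conclusion}
\label{Se:main}

\begin{Thm}
\label{Th:general}
If Assumption \ref{As} holds and $(\pi,A)$ is noetherian, then $\DDD(X,A)$ is stratified and costratified by the noetherian ring $H^*(X,A)$.
\end{Thm}

\begin{proof}
The ring is noetherian by Proposition \ref{Pr:finite}. The category is minimal at every prime by Propositions \ref{Pr:fiber} and \ref{Pr:fields} together with Lemma \ref{Le:descent}.
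\end{proof}

In case (b) of the two theorems of the introduction, $A$ is the product of its $p$-primary parts, and the categories and rings decompose accordingly. So in both proofs we may suppose that Assumption \ref{As} holds.

\begin{proof}[Proof of Theorem \ref{Th:main}]
The second assertion is Theorem \ref{Th:general} for the covering $BG^\circ\to BG$. For noetherian pairs the first assertion follows by Proposition \ref{Pr:finite} and Lemma \ref{Le:rho}. In general, $A$ is the filtered union of its finitely generated $\pi$-stable subrings, and these give noetherian pairs. By Lemma \ref{Le:colim} and \cite[Lemma 2.12]{Lau23}, $\rho$ is a limit of homeomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:cochains}]
Take $\tilde X=X$. The functor $\Perf(C^*(X,A))\to\TTT(X,A)$ is fully faithful. So both categories have the same ring $R$, and $U\One=\One$. The assertion follows from Theorem \ref{Th:general} by Lemmas \ref{Le:split} and \ref{Le:descent}.
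\end{proof}

\begin{Remark}
\label{Re:optimal}
Assume that $A$ has characteristic $n\ge1$ and that $\TTT_{A,G}$ is End-finite. Then (b) holds and $(\pi,A)$ is noetherian. Indeed, $R_{A,G}$ is noetherian and $H^*(BG^\circ,A)$ is finite over it, which gives the second claim in degree zero. Let $p$ divide $n$. The module $H^*(BG^\circ,A\otimes^L_\ZZ\FF_p)$ is finite as well. It surjects onto $H^*(BG^\circ,A/p)$ since $A\otimes^L_\ZZ\FF_p\to A/p$ splits in $D(\ZZ)$. So the latter ring is noetherian. Its subring $H^*(BG^\circ,\FF_p)$ is a direct summand as a module over this subring, hence noetherian.
\end{Remark}

\begin{Remark}
\label{Re:examples}
Neither of the finiteness conditions on $G$ can be omitted.

(1) Let $G=B\ZZ/p$ and $A=\ZZ$, so that $BG=K(\ZZ/p,2)$. A non-zero class gives a map $BS^1\to BG$ and a functor $\TTT_{\ZZ,G}\to\TTT_{\FF_p,S^1}$, whose target has two primes. The classes of positive degree in $H^*(BG,\ZZ)$ are torsion and therefore vanish on $BS^1$. So the two primes have the same image in $\Spec^h(R_{\ZZ,G})$. Let $M\in\TTT_{\ZZ,G}$ be the cone of the universal class $\FF_p\to\FF_p[2]$. Its image in $\TTT_{\FF_p,S^1}$ is a non-zero extension of two shifts of the cone of a generator of $H^2(BS^1,\FF_p)$, so it lies in exactly one of the two primes. Hence $\rho$ is not injective.

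(2) Let $A=k$ be an algebraic closure of $\FF_p$ and let $G=\operatorname{GL}_2(k)$ as a discrete group. Then $H^*(BG,k)=k$ by \cite[Thm.~6]{Qu}. The representation $\operatorname{Sym}^{p-1}(k^2)$ is free over the group of unipotent upper triangular matrices with entries in $\FF_p$. So it generates a non-zero proper thick tensor ideal, and $\rho$ is not injective.
\end{Remark}

\section{A stable variant}
\label{Se:stable}

Let $G$ be a compact Lie group. Restriction to the base point of $BG$ has a left adjoint, and $A[G]$ is the image of $A$ under it. Its underlying complex $C_*(G,A)$ is perfect. By the projection formula, the thick subcategory generated by $A[G]$ is a tensor ideal of $\TTT_{A,G}$.

\begin{proof}[Proof of Corollary \ref{Co:stable}]
We argue as for finite groups in \cite{Lau23}. By \cite[Prop.~3.11]{Bal05}, $\Spc(\SSS_{A,G})$ is the complement of the support of $A[G]$. The ring $\End^*(A[G])=H_{-*}(G,A)$ vanishes in positive degrees and is a faithful $A^\pi$-module. So its annihilator in $R_{A,G}$ is the ideal of elements of positive degree. By Theorem \ref{Th:main} and \cite[Prop.~2.10]{Lau23}, $\rho$ maps the support of $A[G]$ onto the zero set of this ideal, whose complement is $\Proj(R_{A,G})$.
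\end{proof}

\end{document}
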